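\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{notation*}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Singular problems with gradient constraints]{Singular Elliptic Problems
with Non-strictly Convex Gradient Constraints in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of convex functionals when the gradient is confined to a
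convex set and the integrand is singular on the boundary of that set. For
polytopes and other piecewise smooth constraints, with power or logarithmic
singularities, we prove in every dimension that the minimizer is smooth, with
gradient inside the constraint, exactly where it avoids the two obstacles
determined by its boundary values. For these integrands this is a higher
dimensional counterpart of the planar theorem of De Silva and Savin. We also
extend the regularity theorem of Bartnik and Simon to integrands of
Born--Infeld type over arbitrary convex sets. Both results come from an
interior gradient estimate for fully nonlinear equations, which requires
neither smoothness nor strict convexity of the constraint.\medskip

\noindent\textsc{Mathematics Subject Classification.} 35J87, 35B65, 35J75,
49N60, 35R35.
\end{abstract}
\maketitle

\section{Introduction}

Gradient constraints entered elliptic regularity theory through the
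elastic-plastic torsion problem, in which the Dirichlet energy with a constant
load is minimized under the condition $|Dv|\le1$. Brezis and Stampacchia
\cite{BrSt} proved that its solution lies in $W^{2,s}$ for $s<\infty$, and
Caffarelli and Rivi\`ere \cite{CR} reached $W^{2,\infty}_{\rm loc}$. Brezis and
Sibony \cite{BrSi} identified it with the solution of an obstacle problem.
Nonvariational equations of the form $\max\{F[u],H(Du)\}=0$ were studied by
Evans \cite{Ev}, Ishii and Koike \cite{IK}, and Hynd and Mawi \cite{HM}, among
others. Safdari \cite{S1,S2} obtained optimal regularity in both settings for
constraints which are neither smooth nor strictly convex, by passing to a
double obstacle problem. In these works the operator stays uniformly elliptic
up to the boundary of the constraint.

One of the motivations given in \cite{S1,S2} is a problem for which this is
false. The limit shape of a random surface minimizes $\int G(Dv)\,dx$ among
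functions whose gradient lies in a polygon, and $D^2G$ blows up on the sides of
the polygon \cite{CKP,KOS,KW}. Nothing then says a priori that the gradient
avoids the singular set, even away from the obstacles, so the classical theory
does not apply anywhere. De Silva and Savin \cite{DS} proved that in two
dimensions the minimizer is $C^1$ away from the obstacles, whatever the
behavior of $G$ at the boundary. Much finer results for dimer models are in
\cite{ADPZ}. The methods of both papers are planar. In higher dimensions some
hypothesis on the singularity is needed. Indeed, Mooney \cite{Mo} found a
Lipschitz minimizer in $\R^4$ which is not $C^1$, for an integrand degenerating
only on part of a sphere that encloses the range of the gradient.

The main result available in all dimensions concerns the round constraint and
the Born--Infeld integrand $-\sqrt{1-|p|^2}$. For bounded sources, Bartnik and
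Simon \cite{BS} proved that the minimizer is regular and strictly spacelike off
the light segments which join boundary points. Unbounded sources are treated in
\cite{BI,BIMM,DM}. These works rest on the geometry of Minkowski space. We do
not know of a comparable result for a polyhedral constraint when $n\ge3$.

In this paper we prove such results in every dimension. We follow the notation
of \cite{S1}. Let $K\subset\R^n$ be compact and convex, with $0$ in its
interior. The constraint is the polar set $K^\circ$, and $N$ is the interior of
$K^\circ$. The gauge functions of $K$ and $K^\circ$ are $\gamma$ and
$\gamma^\circ$, so that $\gamma(h)=\max_{p\in K^\circ}\ip ph$. Let $U$ be any
bounded open set, and let $\varphi:\R^n\to\R$ satisfy
\begin{equation}\label{eq:lip}
\varphi(y)-\varphi(x)\le\gamma(y-x)\qquad\text{for all }x,y\in\R^n.
\end{equation}
Let $W$ be the set of Lipschitz functions $v$ on $\R^n$ with $Dv\in K^\circ$
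a.e.\ and $v=\varphi$ outside $U$. Each $v\in W$ satisfies \eqref{eq:lip}.
Hence $-\bar\rho\le v\le\rho$, with equality on $\partial U$, where the
obstacles are given by
\[
\rho(x):=\min_{z\in\partial U}[\gamma(x-z)+\varphi(z)],\qquad
\bar\rho(x):=\min_{z\in\partial U}[\gamma(z-x)-\varphi(z)].
\]

\begin{defn}
The \textbf{non-coincidence set} of $u\in W$, and the set where the obstacles
meet, are
\[
E:=\{x\in U:-\bar\rho(x)<u(x)<\rho(x)\},\qquad
Z:=\{x\in U:-\bar\rho(x)=\rho(x)\}.
\]
\end{defn}

Let $G$ be smooth and convex in $N$, and extend it to $K^\circ$ by lower
semicontinuity, allowing the value $+\infty$. For $f\in L^\infty(U)$ put
\[
J[v]:=\int_U G(Dv)-fv\,dx .
\]
A \emph{minimizer} is a function $u\in W$ with $J[u]=\min_WJ<\infty$. One
exists as soon as $J$ is finite at some element of $W$, in particular whenever
$G$ is bounded. Here is our first result.

\begin{thm}\label{thm:1}
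Let $K^\circ=\{\ell_1\ge0,\dots,\ell_m\ge0\}$, where the $\ell_i$ are smooth
concave functions on $\R^n$ with $\ell_i(0)>0$. Let
\[
G=G_0+\sum_{i=1}^m g_i(\ell_i),\qquad G_0\in C^\infty(\R^n),\quad
g_i\in C^\infty(0,\infty).
\]
Suppose there are $c,C,\beta>0$ such that $D^2G\ge cI$ in $N$, and
\begin{equation}\label{eq:g}
c\,t^{-\beta}\le g_i''(t)\le Ct^{-\beta},\qquad |g_i'''(t)|\le Ct^{-\beta-1}
\qquad\text{for small }t>0.
\end{equation}
If some $\ell_i$ is not affine, suppose $\beta\le4$. If $\beta<1$, suppose $f$
is constant. Then every minimizer $u$ belongs to $W^{2,s}_{\rm loc}(E)$ for all
$s<\infty$, and
\[
Du\in N\ \text{ in }E,\qquad -\dv DG(Du)=f\ \text{ a.e. in }E.
\]
If $f$ is smooth, then $u\in C^\infty(E)$.
\end{thm}

\begin{rem*}
A point $x\in U\setminus E$ is joined to $\partial U$ by a segment on which $u$
has an extreme slope. So either $Du(x)$ does not exist, or it lies on
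$\partial K^\circ$. Thus $E$ is exactly the liquid region, that is, the set
where $u$ is regular and the constraint is inactive. No regularity of
$\partial U$ is assumed, and none of $\varphi$ beyond \eqref{eq:lip}.
\end{rem*}

\begin{rem*}
Every polytope is allowed, simple or not. Curved faces may have flat parts and
may meet tangentially. On a polytope the theorem covers the entropy
$\sum\ell_i\log\ell_i$, the barrier $-\sum\log\ell_i$, and the integrands
$-\sum\ell_i^{1/2}$ and $\sum\ell_i^{3/2}$. For the entropy on the cube, with
$f=0$, the equation is
\[
\sum_{j=1}^n\frac{D^2_{jj}u}{1-(D_ju)^2}=0 .
\]
When $n=2$ this is, up to scaling, the limit shape equation of the multinomial
dimer model on the square lattice \cite{KW}. The surface tension of ordinary
lozenge tilings behaves differently at the vertices, and is not covered.
Compared with \cite{DS}, we assume more about $G$ and conclude more about $u$.
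\end{rem*}

When the singularity is strong enough, the minimizer touches the obstacles only
where it has no choice. To state this for an arbitrary constraint we need a
substitute for the function $1-|p|^2$.

\begin{defn}
A \textbf{regularized distance} is a concave Lipschitz function $\delta$ on
$K^\circ$ which vanishes on $\partial K^\circ$, is positive and $C^2$ in $N$,
and for which the matrix
\[
Q:=D\delta\otimes D\delta-\delta D^2\delta=-\delta^2D^2\log\delta
\]
is positive definite in $N$.
\end{defn}

\begin{notation*}
For a symmetric matrix $A$ we write $A[\xi]:=\ip{A\xi}\xi$, and
$|\xi|_A:=A[\xi]^{1/2}$ if $A\ge0$. The symbols $\lesssim$ and $\simeq$ denote
one-sided and two-sided inequalities up to positive constant factors.
\end{notation*}

\begin{thm}\label{thm:2}
Let $f\in L^\infty(U)$, and suppose one of the following holds.
\begin{enumerate}
\item[\upshape(i)] $K$ is arbitrary, and for some regularized distance $\delta$
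and some $\beta\ge1$ we have, in $N$ and for all $\xi\in\R^n$,
\begin{equation}\label{eq:BI}
D^2G\simeq\delta^{-\beta}Q,\qquad
\big|D_p\big(D^2G[\xi]\big)\big|\lesssim\delta^{-1}D^2G[\xi].
\end{equation}
\item[\upshape(ii)] $K^\circ$ and $G$ are as in Theorem \ref{thm:1}, all the
$\ell_i$ are affine, and $\beta>2$.
\end{enumerate}
Then every minimizer satisfies the conclusions of Theorem \ref{thm:1}, and
$E=U\setminus Z$.
\end{thm}

\begin{rem*}
The set $Z$ depends only on the boundary data. It is empty if \eqref{eq:lip} is
strict for distinct $x,y\in\partial U$, and then $u$ is regular in all of $U$.
For the unit ball, $\delta=1-|p|^2$ and $G=-\sqrt\delta$ satisfy \eqref{eq:BI}
with $\beta=\frac32$, and $Z$ consists of the light segments between boundary
points. This is the interior regularity theorem of \cite{BS}, for sources
$f(x)$ and data satisfying \eqref{eq:lip}. By Proposition \ref{prop:dist},
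\emph{every} $K^\circ$ has a regularized distance for which $-\sqrt\delta$ and
$-\log\delta$ satisfy \eqref{eq:BI}.
\end{rem*}

\begin{rem*}
The threshold in (ii) cannot be lowered. For each $\beta\in(0,2)$, Proposition
\ref{prop:crease} gives a minimizer with $Z=\emptyset$ which has a crease along
a segment. Hence Theorem \ref{thm:1} fails if $E$ is replaced by
$U\setminus Z$. We do not know whether (ii) extends to $\beta=2$.
\end{rem*}

Both theorems are consequences of the next estimate, which uses no variational
structure. Its assumptions are stated in Section \ref{sec:prelim}. They allow
nonconvex operators $F(p,M)$, and they involve a regularized distance $\delta$
and a weight $\Lambda$ measuring the size of $F$.

\begin{thm}\label{thm:3}
Let $K$ be arbitrary, and let $F$ satisfy Assumption \ref{as:1}. Suppose
$u\in W$ satisfies
\begin{equation}\label{eq:F}
f^-\le F(Du,D^2u)\le f^+\qquad\text{in }U,\text{ where }Du\in N,
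\end{equation}
in the viscosity sense. Here $f^\pm$ are constants with
$0\le f^+-f^-\le\Theta\Lambda\delta$ in $N$, for some constant $\Theta$. Then
for every $\tau>0$ there is $\eps>0$ such that
\[
\delta(Du(x))\ge\eps
\]
at each point of differentiability $x\in U$ with
$-\bar\rho(x)+\tau\le u(x)\le\rho(x)-\tau$. The number $\eps$ depends only on
$\tau,K,\delta,\Theta,\diam U$ and the constants in Assumption \ref{as:1}.

If in addition Assumption \ref{as:2} holds and $f^-\le0\le f^+$, then
$E=U\setminus Z$.
\end{thm}

\begin{rem*}
Every uniformly elliptic operator $F(D^2u)$ with $F(0)=0$ satisfies Assumption
\ref{as:1}, for every $K$. For such operators, Theorem \ref{thm:3} removes the
strict convexity of $\gamma$ from the description of $E$ in
\cite[Proposition 2]{S1}.
\end{rem*}

For a polytope, the cone $\gamma$ has edges, and their curvature spoils the
comparison of $u$ with cones on which the argument of \cite{BS} is built. We
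compare instead $u(y)-u(x)$ with the support function of $\{\delta\ge\eps\}$,
evaluated at $y-x$. The curvature of the edges is then multiplied only by the
\emph{change} of the coefficients between the two points. Doubling the
variables to bound a gradient is the method of Ishii and Lions \cite{IL}, and
our localization of it is similar to the one in \cite{IS}. The main new step is
to maximize over $\eps$ as well, against the weight $\eps\log\eps$. This
produces the strong concavity which usually comes from Hopf's barrier.

Section \ref{sec:prelim} contains the assumptions, the properties of these
support functions, and the inequality that holds at a two-point maximum. In
Section \ref{sec:3} we prove Theorem \ref{thm:3}, and in Section \ref{sec:12}
we deduce Theorems \ref{thm:1} and \ref{thm:2}. Appendix \ref{app:A} constructs
a regularized distance for an arbitrary convex set, and Appendix \ref{app:B}
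constructs the minimizer with a crease.

\section{Assumptions and Preliminaries}\label{sec:prelim}

The equation is imposed only where the constraint is inactive, in the following
sense.

\begin{defn}
A function $u\in W$ satisfies \eqref{eq:F} in the \emph{viscosity sense} if the
following holds whenever $x\in U$ and $\phi$ is $C^2$ near $x$ with
$D\phi(x)\in N$. If $u-\phi$ has a local maximum at $x$, then
$F(D\phi(x),D^2\phi(x))\le f^+$. If it has a local minimum at $x$, then
$F(D\phi(x),D^2\phi(x))\ge f^-$.
\end{defn}

Given a regularized distance $\delta$, a point $p\in N$ and $L>0$, consider the
convex set
\[
N_L(p):=\{q\in N:\ |q-p|\le L\delta(p),\ \ \delta(q)\ge\tfrac12\delta(p)\}.
\]
We denote the space of symmetric matrices by $\mathcal S^{n\times n}$.

\begin{assumption}\label{as:1}
The function $F:N\times\mathcal S^{n\times n}\to\R$ is continuous, and
$F(p,0)=0$. There are a regularized distance $\delta$, a function
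$\Lambda:N\to(0,\infty)$, a family $\mathcal A$ of maps from $N$ to the
nonnegative symmetric matrices, and constants $C_L$ $(L>0)$, with the following
properties.
\begin{enumerate}
\item[\upshape(a)] For all $q,q'\in N$ and $X,Y\in\mathcal S^{n\times n}$,
\[
F(q',X)-F(q,Y)\le\sup_{A\in\mathcal A}\big[\tr(A(q)Y)-\tr(A(q')X)\big].
\]
\item[\upshape(b)] For all $A\in\mathcal A$, $p\in N$ and $q\in N_L(p)$,
\[
C_L^{-1}\Lambda(p)\,D\delta(p)\otimes D\delta(p)\le A(q)\le C_L\Lambda(p)I .
\]
\item[\upshape(c)] For all $A\in\mathcal A$, $p\in N$, $q,q'\in N_L(p)$ and
$\xi\in\R^n$,
\[
\big|\,|\xi|_{A(q)}-|\xi|_{A(q')}\big|\le
C_L\Lambda(p)^{1/2}\,\frac{|q-q'|}{\delta(p)}\,|\xi|_{Q(p)} .
\]
\end{enumerate}
\end{assumption}

Part (a) holds for quasilinear operators $-\tr(A(p)M)$, and for Bellman and
Isaacs operators formed from them. Part (b) asks for ellipticity in the normal
direction only. Part (c) lets the coefficients vary on the scale of the
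distance to $\partial K^\circ$.

\begin{assumption}\label{as:2}
In the setting of Assumption \ref{as:1}, we have $A(q)\le C_L\Lambda(p)Q(p)$
for all $A\in\mathcal A$, $p\in N$ and $q\in N_L(p)$.
\end{assumption}

In this section and the next, $F$ and $u$ are as in Theorem \ref{thm:3}. A
constant is \emph{structural} if it depends only on $K,\delta,\Theta,\diam U$
and the numbers $C_L$. By the \emph{strong case} we mean that Assumption
\ref{as:2} holds and $f^-\le0\le f^+$.

\subsection{Approximation of the gauge function}

Let $\bar\eps:=\frac12\delta(0)$. For $0<\eps<\bar\eps$ define
\[
\Gamma(h,\eps):=\max\{\ip ph:\ p\in K^\circ,\ \delta(p)\ge\eps\}.
\]

\begin{lem}\label{lem:Gamma}
The function $\Gamma$ is $C^2$ on $\{h\ne0\}$. At such a point put
\[
p:=D_h\Gamma,\qquad \nu:=-D\delta(p),\qquad T:=D^2_h\Gamma .
\]
Then $\delta(p)=\eps$, and there are structural constants $c_0,C_0>0$ such that
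\begin{gather}
c_0\eps|h|\le\gamma(h)-\Gamma(h,\eps)\le C_0\eps|h|,\qquad
|\Gamma_\eps|\le C_0|h|,\qquad |\nu|\ge c_0,\label{eq:G1}\\
\Gamma_{\eps\eps}\le0,\qquad \ip{\partial_\eps p}\nu=-1,\label{eq:G2}\\
T\nu=0,\qquad 0\le T\le\frac{C_0\eps}{|h|}\,Q(p)^{-1}.\label{eq:G3}
\end{gather}
\end{lem}

\begin{proof}
At any point $p$ with $\delta(p)=\eps$, concavity gives
$\ip\nu p\ge\delta(0)-\eps\ge\bar\eps$. Hence $|\nu|\simeq1$. Let
$S:=-D^2\delta(p)\ge0$. Since $Q=\nu\otimes\nu+\eps S$ is positive definite,
$S$ is positive definite on $\nu^\perp$. So $\{\delta=\eps\}$ is a $C^2$
hypersurface with positive curvature. The maximum defining $\Gamma$ is
therefore attained at a unique point $p$, characterized by
\[
h=-\mu D\delta(p),\qquad\delta(p)=\eps,\qquad\mu>0 .
\]
In particular $\mu\simeq|h|$. The linearization of this system is
\[
\dot h=\mu S\dot p+\dot\mu\,\nu,\qquad\dot\eps=-\ip\nu{\dot p},
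\]
which is invertible. So $p,\mu$ are $C^1$ functions of $(h,\eps)$.
Differentiating $\Gamma=\ip ph$ gives $D_h\Gamma=p$ and $\Gamma_\eps=-\mu$.
Thus $\Gamma$ is $C^2$. As $\Gamma(h,\eps)\to\gamma(h)$ when $\eps\to0$, we
also get \eqref{eq:G1}.

For $\dot h=0$ and $\dot\eps=1$ we find $\ip\nu{\dot p}=-1$ and
$\dot\mu=\mu S[\dot p]\ge0$. This is \eqref{eq:G2}. For $\dot\eps=0$ we have
$\dot p=T\dot h\perp\nu$. Hence $T\nu=0$, and
\[
T[\dot h]=\ip{\dot p}{\dot h}=\mu S[\dot p]=\frac\mu\eps|\dot p|_Q^2 .
\]
Since $\ip{\dot p}{\dot h}\le|\dot p|_Q|\dot h|_{Q^{-1}}$, it follows that
$T[\dot h]\le\frac\eps\mu Q^{-1}[\dot h]$.
\end{proof}

We enlarge $C_0$ so that $C_0\ge1$, and so that it bounds the Lipschitz
constants of $\delta$ and $\gamma$.

\subsection{The inequality at a two-point maximum}

The next lemma compares the Hausdorff distance between two ellipsoids with the
distance between their matrices. Estimates of this kind are due to Goffin and
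Hoffman \cite{GH}. We include a short proof.

\begin{lem}\label{lem:root}
Let $A,A'\ge0$ and $Q>0$ be symmetric matrices with
$\big||\xi|_A-|\xi|_{A'}\big|\le\theta|\xi|_Q$ for all $\xi$. Then there are
$n\times n$ matrices $\Sigma,\Sigma'$ such that $A=\Sigma\Sigma^T$,
$A'=\Sigma'\Sigma'^T$, and
\[
\tr\big(Q^{-1}(\Sigma-\Sigma')(\Sigma-\Sigma')^T\big)\le16n^2\theta^2 .
\]
\end{lem}

\begin{proof}
After a linear change of variables we may assume $Q=I$. Let $\Sigma,\Sigma'$ be
the nonnegative square roots. Let $e,e'$ be unit eigenvectors of
$\Sigma,\Sigma'$ respectively, with eigenvalues $s,s'$. For $\xi=e\pm e'$, both
$|\xi|_A$ and $|\xi|_{A'}$ are at most $s+s'+\theta$. Hence
$|(A-A')[\xi]|\le4\theta(s+s'+\theta)$. By polarization,
\[
(s+s')\,|s-s'|\,|\ip e{e'}|=|\ip{(A-A')e}{e'}|\le2\theta(s+s'+\theta).
\]
So $|\ip{(\Sigma-\Sigma')e}{e'}|=|s-s'|\,|\ip e{e'}|\le4\theta$ if
$s+s'>\theta$. The same bound is trivial if $s+s'\le\theta$. Now square it, and
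sum over orthonormal eigenbases of $\Sigma$ and $\Sigma'$.
\end{proof}

The equation enters the proof of Theorem \ref{thm:3} only through the following
lemma.

\begin{lem}\label{lem:two}
Let $x\ne y$, $h:=y-x$ and $0<\eps<\bar\eps$, and let $p,\nu,T$ be as in Lemma
\ref{lem:Gamma}. Let $\Omega$ be $C^2$ near $(x,y)$. Suppose that at $(x,y)$
the vectors $q:=D_y\Omega$ and $q':=-D_x\Omega$ belong to $N_L(p)$, and that
\begin{equation}\label{eq:hess}
D^2\Omega[(a,b)]\le T[b-a]+\alpha(|a|^2+|b|^2)-\big(\ip{\xi'}a+\ip\xi b\big)^2
\end{equation}
for all $a,b\in\R^n$, where $\alpha\ge0$ and $\xi,\xi'\in\R^n$. Then the
following hold, with $C$ depending only on $L$ and structural constants.
\begin{enumerate}
\item[\upshape(a)] If $x,y\in U$, and $u(y')-u(x')-\Omega(x',y')$ has a local
maximum at $(x',y')=(x,y)$, then
\[
\ip\xi\nu^2\le C\Big(\frac{|q-q'|^2}{\eps|h|}+\alpha+\eps\Big).
\]
\item[\upshape(b)] In the strong case, if $y\in U$ and $u-\Omega(x,\cdot)$ has
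a local maximum at $y$, then
\[
\ip\xi\nu^2\le C\Big(\frac\eps{|h|}+\alpha+\eps\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Dividing $F$, $f^\pm$ and the elements of $\mathcal A$ by the number
$\Lambda(p)$, we may assume $\Lambda(p)=1$. Then $f^+-f^-\le\Theta\eps$.

(a) By the theorem on sums \cite[Theorem 3.2]{CIL} there are
$X,Y\in\mathcal S^{n\times n}$ such that $(q,Y)$ is in the closed superjet of
$u$ at $y$, $(q',X)$ is in the closed subjet of $u$ at $x$, and
\begin{equation}\label{eq:sums}
Y[b]-X[a]\le D^2\Omega[(a,b)]+\eps(|a|^2+|b|^2)\qquad\text{for all }a,b.
\end{equation}
As $N$ is open and $F$ is continuous, $F(q,Y)\le f^+$ and $F(q',X)\ge f^-$.
Therefore
\begin{equation}\label{eq:low}
-\Theta\eps\le\sup_{A\in\mathcal A}\big[\tr(A(q)Y)-\tr(A(q')X)\big].
\end{equation}
Fix $A\in\mathcal A$. By Assumption \ref{as:1}(c), Lemma \ref{lem:root} and
\eqref{eq:G3}, we can write $A(q)=\Sigma\Sigma^T$ and $A(q')=\Sigma'\Sigma'^T$
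so that $\Delta:=\Sigma-\Sigma'$ satisfies
\[
\tr(T\Delta\Delta^T)\le\frac{C\eps}{|h|}\cdot\frac{|q-q'|^2}{\eps^2}.
\]
By Assumption \ref{as:1}(b) we have $|\ip\nu z|\le C_L^{1/2}|\Sigma^Tz|$ for
all $z$. So $\nu$ is the image under $\Sigma$ of a vector of length at most
$C_L^{1/2}$. Hence there is an orthonormal basis $e_1,\dots,e_n$ with
$\Sigma e_1=\lambda\nu$ and $\lambda^2\ge C_L^{-1}$. Apply \eqref{eq:sums} and
\eqref{eq:hess} to the $n+1$ pairs
\[
(a,b)=(0,\Sigma e_1),\qquad(\Sigma'e_1,0),\qquad(\Sigma'e_j,\Sigma e_j)\quad
(j\ge2),
\]
and add the results. The left sides add up to $\tr(A(q)Y)-\tr(A(q')X)$. Since
$T\Sigma e_1=0$, we have $T[\Sigma e_1]=0$ and $T[\Sigma'e_1]=T[\Delta e_1]$.
So the terms containing $T$ add up to $\tr(T\Delta\Delta^T)$. Of the negative
terms we keep only the one from the first pair. Using the upper bound in
Assumption \ref{as:1}(b), we obtain
\[
\tr(A(q)Y)-\tr(A(q')X)\le C\frac{|q-q'|^2}{\eps|h|}+C(\alpha+\eps)
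-C_L^{-1}\ip\xi\nu^2 .
\]
This bound is uniform in $A$, so \eqref{eq:low} gives the result.

(b) Take $Y=D_y^2\Omega$ and $X=0$. Then $F(q,Y)\le f^+$ and
$F(q',X)=0\ge f^-$, so \eqref{eq:low} holds again. By \eqref{eq:hess} we have
$Y\le T+\alpha I-\xi\otimes\xi$. Assumption \ref{as:2} and \eqref{eq:G3} give
$\tr(A(q)T)\le C\eps/|h|$. Assumption \ref{as:1}(b) gives $\tr A(q)\le C$ and
$A(q)[\xi]\ge C_L^{-1}\ip\xi\nu^2$. The result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

The proof has two steps. Proposition \ref{prop:chord} says that, away from the
obstacles, no chord of the graph of $u$ with a given length has nearly extreme
slope. It takes the place of the theorem of \cite{BS} on the extension of light
segments. Proposition \ref{prop:grad} passes from chords of one fixed length to
the gradient.

\begin{prop}\label{prop:chord}
For all $\tau,r>0$ there is $\eta>0$, depending only on $\tau,r$ and structural
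constants, with the following property. If $\bar x,\bar y\in U$ satisfy
$|\bar y-\bar x|\ge r$ and
\[
u(\bar x)\le\rho(\bar x)-\tau,\qquad u(\bar y)\ge-\bar\rho(\bar y)+\tau,
\]
then
\begin{equation}\label{eq:chord}
u(\bar y)-u(\bar x)\le\gamma(\bar y-\bar x)-\eta .
\end{equation}
In the strong case this holds for $\bar x\in\overline U$, without the condition
on $u(\bar x)$.
\end{prop}

\begin{proof}
In Part I we construct a family of test functions, indexed by $\eps$, which
keeps the two points away from $\partial U$. In Part II we show that if
\eqref{eq:chord} fails, then a certain maximum is interior with respect to
$\eps$ as well. In Part III we vary $\eps$ to contradict Lemma \ref{lem:two}.

\medskip\noindent PART I:\medskip

Set $C_1:=C_0\diam U$, $M:=C_1/\tau$ and $\sigma:=c_0r/4$. Let $\tilde\gamma$
be a mollification of $\gamma$ by an even kernel, on a scale so small that
$2M\tilde\gamma(0)\le\sigma$. Then $\tilde\gamma\ge\gamma$ by convexity,
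$D\tilde\gamma\in K^\circ$, and $D^2\tilde\gamma$ is bounded in terms of
$\tau,r$ and structural constants. For $x,y\in\overline U$, and
$\eps\in(0,\bar\eps)$ with $M\eps\le\frac14$, define
\begin{align*}
\psi(x,y)&:=u(\bar y)-u(\bar x)+\tilde\gamma(y-\bar y)+\tilde\gamma(\bar x-x),\\
\Omega(x,y,\eps)&:=(1-M\eps)\,\Gamma(y-x,\eps)+M\eps\,\psi(x,y),\\
\Psi(x,y,\eps)&:=u(y)-u(x)-\Omega(x,y,\eps).
\end{align*}
Then
\begin{equation}\label{eq:Psi}
\Psi=(1-M\eps)\big[u(y)-u(x)-\Gamma(y-x,\eps)\big]-M\eps\,w(x,y),
\end{equation}
where
\[
w(x,y):=\big[\tilde\gamma(y-\bar y)-u(y)+u(\bar y)\big]
+\big[\tilde\gamma(\bar x-x)+u(x)-u(\bar x)\big].
\]
Both brackets are nonnegative, because $u$ satisfies \eqref{eq:lip}. If
$y\in\partial U$, the first is at least $\bar\rho(\bar y)+u(\bar y)\ge\tau$. If
$x\in\partial U$, the second is at least $\rho(\bar x)-u(\bar x)\ge\tau$. So by
\eqref{eq:G1} and the choice of $M$,
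\begin{equation}\label{eq:up}
\Psi\le C_0\eps|y-x|\le C_1\eps,\qquad\text{and}\qquad
\Psi\le0\ \text{ if $x$ or $y$ lies on }\partial U .
\end{equation}

\medskip\noindent PART II:\medskip

Let $\kappa>0$ be a small constant, to be fixed in Part III. Choose
$\eps_0\in(0,\bar\eps)$ with $M\eps_0\le\frac14$ and $2MC_1\eps_0\le\kappa$.
Put
\[
\chi(\eps):=C_1\eps+\kappa\,\eps\log(\eps/\eps_0),\qquad
\eps_1:=\eps_0e^{-C_1/\kappa},
\]
so that $\chi(\eps_1)=0$. Choose $\eps_2\in(0,\eps_1)$ with
$\kappa\eps_2\log(\eps_0/\eps_2)<\sigma\eps_1$, and set $\eta:=\sigma\eps_2$.

Suppose \eqref{eq:chord} fails. Then \eqref{eq:Psi} and \eqref{eq:G1} give, for
$\eps\in[\eps_2,\eps_0]$,
\begin{equation}\label{eq:down}
\Psi(\bar x,\bar y,\eps)\ge\tfrac34c_0r\eps-\eta-2M\eps\tilde\gamma(0)
\ge\sigma\eps .
\end{equation}
Let $(x,y,\eps)$ be a maximum point of $\Psi-\chi$ over
$\overline U\times\overline U\times[\eps_2,\eps_0]$. Testing with
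$(\bar x,\bar y,\eps_1)$ shows that the maximum is at least $\sigma\eps_1$. On
the other hand, \eqref{eq:up} gives $\Psi-\chi\le\kappa\eps\log(\eps_0/\eps)$,
which is less than $\sigma\eps_1$ at both ends of the interval. Hence
$\eps_2<\eps<\eps_0$. Moreover
$\Psi(x,y,\eps)\ge\Psi(\bar x,\bar y,\eps)\ge\sigma\eps$. So by \eqref{eq:up},
\[
x,y\in U,\qquad|h|\ge\sigma/C_0,\qquad\text{where }h:=y-x .
\]

\medskip\noindent PART III:\medskip

Let $p,\nu,T$ correspond to $(h,\eps)$. At the maximum point,
\begin{align*}
q&:=D_y\Omega=(1-M\eps)p+M\eps\,D\tilde\gamma(y-\bar y),\\
q'&:=-D_x\Omega=(1-M\eps)p+M\eps\,D\tilde\gamma(\bar x-x).
\end{align*}
By concavity, $\delta(q)$ and $\delta(q')$ are at least $\frac34\eps$. Thus
with $L:=M\diam K^\circ$ we have $q,q'\in N_L(p)$ and $|q-q'|\le L\eps$.

Put $\zeta':=\partial_\eps D_x\Omega$, $\zeta:=\partial_\eps D_y\Omega$ and
$\tilde q:=D\tilde\gamma(y-\bar y)$. Concavity also gives
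$\ip{\tilde q-p}\nu\le\delta(p)-\delta(\tilde q)\le\eps$. So by \eqref{eq:G2},
\begin{equation}\label{eq:zeta}
\ip\zeta\nu=(1-M\eps)\ip{\partial_\eps p}\nu+M\ip{\tilde q-p}\nu
\le-1+2M\eps\le-\tfrac12 .
\end{equation}
Since $\eps$ is an interior maximum point, $\partial_\eps(\Omega+\chi)=0$. By
\eqref{eq:G1}, \eqref{eq:G2} and the choice of $\eps_0$,
\begin{equation}\label{eq:ee}
\partial_\eps^2(\Omega+\chi)=(1-M\eps)\Gamma_{\eps\eps}-2M\Gamma_\eps
+\frac\kappa\eps\le2MC_1+\frac\kappa\eps\le\frac{2\kappa}\eps .
\end{equation}

Now let $\eps$ move with the two points. For small $a,b\in\R^n$ put
$l(a,b):=\ip{\zeta'}a+\ip\zeta b$, and
\[
\hat\Omega(x+a,y+b):=(\Omega+\chi)\Big(x+a,\ y+b,\ \eps-\frac\eps{2\kappa}\,l(a,b)\Big).
\]
Then $u(y')-u(x')-\hat\Omega(x',y')$ has a local maximum at $(x,y)$. There we
have $D_y\hat\Omega=q$ and $-D_x\hat\Omega=q'$. By \eqref{eq:ee},
\begin{align*}
D^2\hat\Omega[(a,b)]&\le D^2_{(x,y)}\Omega[(a,b)]-\frac\eps\kappa\,l^2
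+\frac{2\kappa}\eps\cdot\frac{\eps^2}{4\kappa^2}\,l^2\\
&\le T[b-a]+M\eps\,\|D^2\tilde\gamma\|_\infty(|a|^2+|b|^2)
-\frac\eps{2\kappa}\,l^2 .
\end{align*}
We apply Lemma \ref{lem:two}(a) with
$(\xi',\xi)=(\eps/2\kappa)^{1/2}(\zeta',\zeta)$. In view of \eqref{eq:zeta},
\[
\frac\eps{8\kappa}\le C\Big(\frac{C_0L^2}\sigma+M\|D^2\tilde\gamma\|_\infty+1\Big)\eps
=:C_2\eps .
\]
The constant $C_2$ depends only on $\tau,r$ and structural constants, and not
on $\kappa$. Choosing $\kappa<1/(8C_2)$ gives a contradiction.

In the strong case we keep $x=\bar x$ throughout, and maximize over $(y,\eps)$
only. The condition on $u(\bar x)$ served only to exclude $x\in\partial U$,
which is no longer necessary. Lemma \ref{lem:two}(b) again gives
$\eps/(8\kappa)\le C_2\eps$, with a different $C_2$ that is independent of
$\kappa$.
\end{proof}

It is essential in the next proposition that the ratio $r/R$ does not depend on
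$\eta$.

\begin{prop}\label{prop:grad}
There is a structural constant $c_1\in(0,1)$ with the following property. Let
$R\le1$, $B_{2R}(x_0)\subset U$, $r:=c_1R$ and $\eta>0$. Suppose that
\[
u(y)-u(x)\le\gamma(y-x)-\eta\qquad\text{whenever }|x-x_0|\le R,\ |y-x|=r .
\]
Then for every $\eps\in(0,\bar\eps)$ with $\eps\le c_1\eta/r$ we have
\[
u(x_0+h)-u(x_0)\le\Gamma(h,\eps)\qquad\text{for }|h|\le r .
\]
\end{prop}

\begin{proof}
Let $\theta:=1/(8C_0)$ and $C_3:=C_0+\theta$, and assume $C_3c_1\le\theta$.
Write $h=y-x$. On the set $\{|x-x_0|\le R,\ |h|\le r\}$ consider
\[
\Omega(x,y):=\Gamma(h,\eps)-\theta\eps\frac{|h|^2}r+C_3\eps r\frac{|x-x_0|^2}{R^2},
\qquad\Psi:=u(y)-u(x)-\Omega .
\]
It suffices to prove $\Psi\le0$, and then to take $x=x_0$. Suppose instead that
$\Psi$ has a positive maximum at $(x,y)$. By \eqref{eq:G1},
\[
\Psi\le\big[u(y)-u(x)-\gamma(h)\big]+C_3\eps\Big(|h|-r\frac{|x-x_0|^2}{R^2}\Big).
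\]
The first bracket is nonpositive, so
\begin{equation}\label{eq:loc}
|x-x_0|^2<R^2|h|/r .
\end{equation}
In particular $h\ne0$ and $|x-x_0|<R$. Also $|h|<r$, because
$C_3\eps r\le\eta$. So the maximum is interior. Let $p,\nu,T$ correspond to
$(h,\eps)$. Then
\[
q:=D_y\Omega=p-2\theta\eps\frac hr,\qquad
q':=-D_x\Omega=q-2C_3\eps r\frac{x-x_0}{R^2}.
\]
Both vectors are within $4\theta\eps=\eps/(2C_0)$ of $p$, so they belong to
$N_1(p)$. By \eqref{eq:loc},
\[
\frac{|q-q'|^2}{\eps|h|}\le4C_3^2\,\frac{\eps r}{R^2}.
\]
Furthermore, \eqref{eq:hess} holds with $\alpha=2C_3\eps r/R^2$ and
$\xi=-\xi'=(2\theta\eps/r)^{1/2}\nu/|\nu|$. Since $|\nu|\ge c_0$, Lemma
\ref{lem:two}(a) gives
\[
\frac\eps r\le C\Big(\frac{\eps r}{R^2}+\eps\Big),\qquad\text{hence}\qquad
1\le C(c_1^2+c_1),
\]
with $C$ structural. This is false if $c_1$ is small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:3}}]
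The functions $\rho-u$ and $u+\bar\rho$ are Lipschitz with constant $2C_0$, and
vanish on $\partial U$. Suppose both are at least $\tau$ at $x_0\in U$, and let
$R:=\min\{1,\tau/(8C_0)\}$. Then both are at least $\tau/2$ on $B_{2R}(x_0)$,
and so this ball lies in $U$. Proposition \ref{prop:chord}, applied with
$\tau/2$ and $r=c_1R$, gives the hypothesis of Proposition \ref{prop:grad}.
Hence $u(x_0+h)-u(x_0)\le\Gamma(h,\eps)$ for small $h$, where $\eps$ depends
only on $\tau$ and structural constants. If $u$ is differentiable at $x_0$,
then $\ip{Du(x_0)}h\le\Gamma(h,\eps)$ for all $h$. Since $\Gamma(\cdot,\eps)$
is the support function of the compact convex set $\{\delta\ge\eps\}$, we get
$\delta(Du(x_0))\ge\eps$.

Now consider the strong case. Clearly $E\subset U\setminus Z$. Let
$\bar y\in U$ with $u(\bar y)=\rho(\bar y)$. Then
$u(\bar y)-u(\bar x)=\gamma(\bar y-\bar x)$ for some $\bar x\in\partial U$. By
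Proposition \ref{prop:chord} this forces $u(\bar y)=-\bar\rho(\bar y)$, that
is, $\bar y\in Z$.

For the other obstacle, consider $\tilde u(x):=-u(-x)$ on $-U$. Its gradient
lies in $K^\circ$, and its upper and lower obstacles are $\bar\rho(-x)$ and
$-\rho(-x)$. It satisfies \eqref{eq:F} with the operator $-F(p,-M)$ and the
bounds $-f^+,-f^-$. This operator satisfies Assumptions \ref{as:1} and
\ref{as:2} with the same $\mathcal A$. Applying the previous paragraph to
$\tilde u$ shows that every point of $U$ where $u=-\bar\rho$ lies in $Z$.
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:12}

In this section we take
\[
A:=D^2G,\qquad F(p,M):=-\tr(A(p)M),\qquad\mathcal A:=\{A\},\qquad
\Lambda:=\delta^{-\beta}.
\]
Assumption \ref{as:1}(a) is then trivial.

\begin{lem}\label{lem:visc}
Let $u$ be a minimizer, and let $f^-\le f\le f^+$ a.e. Then $u$ satisfies
\eqref{eq:F} in the viscosity sense.
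\end{lem}

\begin{proof}
Suppose $u-\phi$ has a local maximum, equal to $0$, at $x_0\in U$, where
$D\phi(x_0)\in N$ and $F(D\phi(x_0),D^2\phi(x_0))>f^+$. Adding $|x-x_0|^4$ to
$\phi$ makes the maximum strict. On a small closed ball $B\subset U$ about
$x_0$ we have $D\phi\in N$ and $-\dv DG(D\phi)>f^+$. For small $t>0$ the
function $w:=(u-\phi+t)^+$ on $B$ vanishes near $\partial B$, and we extend it
by zero. Then $u-w\in W$. By convexity,
\[
J[u]-J[u-w]\ge\int_B\ip{DG(D\phi)}{Dw}-fw\,dx
=\int_B\big(-\dv DG(D\phi)-f\big)w\,dx>0,
\]
a contradiction. The other inequality is proved in the same way.
\end{proof}

\begin{lem}\label{lem:reg}
Suppose $D^2G>0$ in $N$, and Assumption \ref{as:1} holds with the above
choices. Let $f$ be bounded, and constant if $\beta<1$. Then every minimizer
satisfies the conclusions of Theorem \ref{thm:1}. If also $\beta\ge1$ and
Assumption \ref{as:2} holds, then $E=U\setminus Z$.
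\end{lem}

\begin{proof}
If $\beta<1$, take $f^\pm=f$. If $\beta\ge1$, then
$\Lambda\delta=\delta^{1-\beta}$ has a positive lower bound, and we take
$f^\pm=\pm\|f\|_\infty$. In both cases Theorem \ref{thm:3} applies, by Lemma
\ref{lem:visc}. This gives the last assertion. It also shows that on each
compact subset of $E$, the gradient of $u$ lies a.e.\ in a compact convex
subset of $N$.

Consequently $u+t\phi\in W$ for $\phi\in C_c^\infty(E)$ and small $|t|$, and
$u$ is a weak solution of $-\dv DG(Du)=f$ in $E$. This equation is locally
uniformly elliptic along $u$, and the rest is classical. Difference quotients
and the De Giorgi--Nash estimate \cite[Theorem 8.24]{GT} show that
$u\in W^{2,2}_{\rm loc}(E)$ and that $Du$ is locally H\"older continuous. Then
$-\tr(A(Du)D^2u)=f$ is a linear equation with H\"older coefficients. The
$W^{2,s}$ and Schauder theories \cite[Lemma 9.16 and Theorem 9.19]{GT} finish
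the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:1}}]
By Lemma \ref{lem:reg} it suffices to check parts (b) and (c) of Assumption
\ref{as:1}. In Part I we choose $\delta$, in Part II we describe $D^2G$, and in
Part III we compare the two. The implicit constants may depend on $L$.

\medskip\noindent PART I:\medskip

Let $k:=\beta-2$ if all the $\ell_i$ are affine and $\beta>2$. Otherwise we
have $\beta\le4$, and we let $k:=\beta/4\le1$. In both cases
\[
0<k\le\beta\le2+2k .
\]
Let $\ell_0(p):=R_0^2-|p|^2$, with $R_0$ so large that $\ell_0\ge1$ on
$K^\circ$. Put $v_i:=D\ell_i$ and $S_i:=-D^2\ell_i\ge0$. By concavity, $N$ is
the set where all the $\ell_i$ are positive. Define
\[
\delta:=\Big(\sum_{i=0}^m\ell_i^{-k}\Big)^{-1/k},\qquad\text{so that}\qquad
D\delta=\sum_{i=0}^m(\delta/\ell_i)^{1+k}v_i .
\]
Then $\delta\le\min_i\ell_i\lesssim\delta$, and $\delta$ is Lipschitz. It is
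concave, being a concave increasing function of the $\ell_i$. Next,
$-\log\delta=\frac1k\log\sum e^{kb_i}$ is a convex function of the quantities
$b_i:=-\log\ell_i$, with partial derivatives $(\delta/\ell_i)^k$. Therefore
\begin{equation}\label{eq:Q}
\delta^{-2}Q[\xi]\ge\sum_{i=0}^m(\delta/\ell_i)^k
\big(\ell_i^{-2}\ip{v_i}\xi^2+\ell_i^{-1}S_i[\xi]\big).
\end{equation}
As $S_0=2I$, the matrix $Q$ is positive definite, so $\delta$ is a regularized
distance. Since $k\le\beta$, we also get
\begin{equation}\label{eq:R}
\Lambda\delta^{-2}Q[\xi]\gtrsim\mathcal R(p,\xi):=\delta^{k-\beta}|\xi|^2
+\sum_{i=1}^m\big(\ell_i^{-\beta-2}\ip{v_i}\xi^2+\ell_i^{-\beta-1}S_i[\xi]\big).
\end{equation}

\medskip\noindent PART II:\medskip

Let $t_0$ be an upper bound for the $\ell_i$ on $K^\circ$. For $0<t\le t_0$ put
$\omega(t):=1+\int_t^{t_0}s^{-\beta}ds$. Then
$t^{1-\beta}\lesssim\omega(t)\lesssim t^{-\beta}$. When $k=\beta/4\le1$ we also
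have $\omega(t)\lesssim t^{k-\beta}$. By \eqref{eq:g}, on $(0,t_0]$,
\[
ct^{-\beta}-C\le g_i''(t)\le Ct^{-\beta},\qquad
c\,\omega(t)-C\le-g_i'(t)\le C\omega(t),
\]
after changing the constants. Now
\[
A=D^2G_0+\sum_{i=1}^m\big(g_i''(\ell_i)\,v_i\otimes v_i-g_i'(\ell_i)S_i\big).
\]
Because $A\ge cI$, the bounded terms can be absorbed, and we obtain
\begin{equation}\label{eq:A}
A[\xi]\simeq|\xi|^2+\sum_{i=1}^m\big(\ell_i^{-\beta}\ip{v_i}\xi^2
+\omega(\ell_i)S_i[\xi]\big).
\end{equation}

The function $p\mapsto S_i(p)[\xi]$ is nonnegative on $\R^n$, and its $C^2$
norm on a fixed neighborhood of $K^\circ$ is at most $C|\xi|^2$. Taylor's
formula therefore gives Glaeser's inequality
\begin{equation}\label{eq:Gl}
|D_p(S_i[\xi])|\lesssim|\xi|\,|\xi|_{S_i}\qquad\text{on }K^\circ .
\end{equation}
We also have $|D_p\ip{v_i}\xi|=|S_i\xi|\lesssim|\xi|_{S_i}$. Integrating along
a segment, we find for $p,q\in K^\circ$ that
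\begin{equation}\label{eq:move}
\begin{aligned}
|\xi|_{S_i(q)}&\lesssim|\xi|_{S_i(p)}+|q-p|\,|\xi|,\\
|\ip{v_i(q)}\xi|&\lesssim|\ip{v_i(p)}\xi|+|q-p|\,|\xi|_{S_i(p)}+|q-p|^2|\xi| .
\end{aligned}
\end{equation}
If $\ell_1,\dots,\ell_m$ are affine, then $v_i$ is constant and $S_i=0$ for
$i\ge1$. In that case all terms below which contain $\omega$, or which arise as
errors in \eqref{eq:move}, are absent. So in estimating those terms we may
assume $k=\beta/4\le1$.

\medskip\noindent PART III:\medskip

Let $q\in N_L(p)$. Then $|q-p|\lesssim\min\{\delta(p),\delta(q)\}$. Hence
$\ell_i(q)\simeq\ell_i(p)$ and $\delta(q)\simeq\delta(p)$, and we need not say
at which point these functions are evaluated. The bound
$A(q)\lesssim\Lambda(p)I$ is immediate from \eqref{eq:A}. For the lower bound
we use $2+2k\ge\beta$, and then \eqref{eq:move} with $p,q$ interchanged:
\begin{align*}
\Lambda(p)\ip{D\delta(p)}\xi^2&\lesssim\sum_{i=0}^m\ell_i^{-\beta}\ip{v_i(p)}\xi^2\\
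&\lesssim|\xi|^2+\sum_{i=1}^m\big(\ell_i^{-\beta}\ip{v_i(q)}\xi^2
+\ell_i^{2-\beta}S_i(q)[\xi]+\ell_i^{4-\beta}|\xi|^2\big)\lesssim A(q)[\xi].
\end{align*}
This proves (b).

Next we differentiate $A[\xi]$. By \eqref{eq:g} and \eqref{eq:Gl}, at every
point of $N$,
\begin{multline*}
|D_p(A[\xi])|\lesssim|\xi|^2+\sum_{i=1}^m\Big(\ell_i^{-\beta-1}\ip{v_i}\xi^2
+\ell_i^{-\beta}|\ip{v_i}\xi|\,|\xi|_{S_i}\\
+\ell_i^{-\beta}|\xi|_{S_i}^2+\omega(\ell_i)|\xi|\,|\xi|_{S_i}\Big).
\end{multline*}
From these five terms we split off, respectively, the factors
\[
|\xi|,\quad\ell_i^{-\beta/2}|\ip{v_i}\xi|,\quad\ell_i^{-\beta/2}|\ip{v_i}\xi|,
\quad\ell_i^{(1-\beta)/2}|\xi|_{S_i},\quad\omega(\ell_i)^{1/2}|\xi|_{S_i}.
\]
By \eqref{eq:A}, each of them is at most $C|\xi|_A$. The remaining factors are
\[
|\xi|,\quad\ell_i^{-1-\beta/2}|\ip{v_i}\xi|,\quad\ell_i^{-\beta/2}|\xi|_{S_i},
\quad\ell_i^{-(1+\beta)/2}|\xi|_{S_i},\quad\omega(\ell_i)^{1/2}|\xi|,
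\]
and each of these is at most $C\mathcal R^{1/2}$. Thus
$\big|D_p|\xi|_A\big|\lesssim\mathcal R^{1/2}$ in $N$. Finally, for
$q\in N_L(p)$, \eqref{eq:move} gives
\[
\mathcal R(q,\xi)\lesssim\mathcal R(p,\xi)+\delta^{1-\beta}|\xi|^2
\lesssim\mathcal R(p,\xi).
\]
Here the extra term occurs only in the non-affine case, where $k\le1$. We
integrate along segments in the convex set $N_L(p)$ and use \eqref{eq:R}. This
proves (c).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:2}}]
By Lemma \ref{lem:reg} it suffices to check Assumptions \ref{as:1} and
\ref{as:2}. In case (ii) the first was just proved, with $k=\beta-2$. For this
$k$, \eqref{eq:Q} and \eqref{eq:A} give, for $q\in N_L(p)$,
\[
\Lambda(p)Q(p)[\xi]\ge\sum_{i=1}^m\ell_i^{-\beta}\ip{v_i}\xi^2
+2\ell_0^{1-\beta}|\xi|^2\gtrsim A(q)[\xi].
\]
This is Assumption \ref{as:2}.

In case (i) we have $|D_p\log A[\xi]|\lesssim1/\delta$ for $\xi\ne0$.
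Integrating within $N_L(p)$, we get
\[
A(q)\simeq A(p)\simeq\Lambda(p)Q(p)\ge\Lambda(p)\,D\delta(p)\otimes D\delta(p)
\qquad\text{for }q\in N_L(p).
\]
This gives Assumption \ref{as:2}, and the lower bound in Assumption
\ref{as:1}(b). It also gives
\[
\big|D_q|\xi|_{A(q)}\big|\lesssim\delta(p)^{-1}|\xi|_{A(q)}
\lesssim\delta(p)^{-1}\Lambda(p)^{1/2}|\xi|_{Q(p)},
\]
and hence (c). For the upper bound in (b), consider the ball of radius
$\delta(p)/(2C_0)$ about $p$, which lies in $N_1(p)$. On this ball
$-\log\delta$ has bounded oscillation, and its Hessian is comparable to
$\delta(p)^{-2}Q(p)$. Taking second differences shows that $Q(p)\lesssim I$.
\end{proof}

\appendix
\section{Regularized Distances for Arbitrary Convex Sets}\label{app:A}

We adapt the implicit mollification of Lieberman \cite{Li}. We use a kernel
with polynomial tails, because such a kernel dominates its own derivatives.

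\begin{prop}\label{prop:dist}
Every $K^\circ$ has a regularized distance $\delta\in C^\infty(N)$ with the
following property. If $\beta>1$ and $g'(t)=-t^{1-\beta}$, then $G=g(\delta)$
satisfies \eqref{eq:BI}.
\end{prop}

\begin{proof}
Let $\phi(z):=c(1+|z|^2)^{-n-2}$, normalized to have integral one, and let
$\phi_s:=s^{-n}\phi(\cdot/s)$. Set
\[
H(s,p):=s+\int\gamma^\circ(p+sz)\,\phi(z)\,dz .
\]
This function is convex and Lipschitz, it is smooth for $s>0$, and
$H(0,p)=\gamma^\circ(p)$. The integral is even and convex in $s$, so
$1\le H_s\le C$ for $s>0$. For $p\in K^\circ$ define $\delta(p)\ge0$ by
$H(\delta(p),p)=1$. Then $\delta$ is Lipschitz, vanishes exactly on
$\partial K^\circ$, and is smooth in $N$. It is concave because
$\{s\ge0,\ H\le1\}$ is convex.

Let $\mathfrak m:=D^2\gamma^\circ$, a measure with values in the nonnegative
matrices. As $\gamma^\circ$ is Lipschitz, the mass of $\tr\mathfrak m$ in any
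ball of radius $R$ is at most $CR^{n-1}$. Write $z=(p'-p)/s$. Summing over
dyadic annuli gives
\begin{equation}\label{eq:mass}
s\int(1+|z|)^2\phi_s(p'-p)\,\tr\mathfrak m(dp')\le C .
\end{equation}
Approximating $\gamma^\circ$ by smooth functions, we also find
\[
D^2H[(t,\xi)]=\int\phi_s(p'-p)\,\mathfrak m(dp')[\xi+tz].
\]
Put $P:=t^2+sD^2H[(t,\xi)]$. By \eqref{eq:mass} we have $|D^2H|\lesssim1/s$.
Let $\partial$ be any first order partial derivative in $(s,p)$. Then
$|\partial\phi_s(p'-p)|\lesssim\phi_s(p'-p)/s$ and $|\partial z|\le(1+|z|)/s$.
So the Cauchy--Schwarz inequality and \eqref{eq:mass} give, for fixed
$(t,\xi)$,
\begin{equation}\label{eq:third}
\big|\partial\big(D^2H[(t,\xi)]\big)\big|\lesssim s^{-2}P .
\end{equation}

Now take $s=\delta(p)$ and $t=\ip{D\delta(p)}\xi$. Differentiating
$H(\delta(p),p)=1$ twice gives $-D^2\delta[\xi]=D^2H[(t,\xi)]/H_s$. Hence
\begin{equation}\label{eq:QP}
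Q[\xi]=t^2+\frac\delta{H_s}D^2H[(t,\xi)]\simeq P\lesssim|\xi|^2 .
\end{equation}
If $Q[\xi]=0$, then $t=0$ and $\mathfrak m[\xi]=0$. So $\gamma^\circ$ is affine
on every line parallel to $\xi$, which forces $\xi=0$. Thus $\delta$ is a
regularized distance.

Since $0\le-\delta D^2\delta\le Q\lesssim I$, we have
$|D_pt|=|D^2\delta\,\xi|\lesssim|\xi|_Q/\delta$. In particular
$|D_p(t^2)|\lesssim Q[\xi]/\delta$. Now differentiate the identity in
\eqref{eq:QP} with respect to $p$. The factor $\delta/H_s$ has bounded
gradient. The gradient of $D^2H[(t,\xi)]$ has two parts. One is controlled by
\eqref{eq:third}. The other comes from the variation of $t$, and is at most
\[
2\,D^2H[(t,\xi)]^{1/2}\,H_{ss}^{1/2}\,|D_pt|\lesssim\delta^{-2}P .
\]
Therefore $|D_p(Q[\xi])|\lesssim Q[\xi]/\delta$. Finally,
\[
D^2G[\xi]=\delta^{-\beta}\big(Q[\xi]+(\beta-2)t^2\big),\qquad0\le t^2\le Q[\xi].
\]
As $\beta>1$, both parts of \eqref{eq:BI} follow.
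\end{proof}

\section{A Minimizer with a Crease}\label{app:B}

The following example is obtained by the classical hodograph transform. Its
singular set is a segment of the kind allowed by \cite[Theorem 1.3]{DS}.

\begin{prop}\label{prop:crease}
Let $0<\beta<2$, $K^\circ=[-1,1]^2$ and $f=0$. There are an integrand $G$ as in
Theorem \ref{thm:1}, a disk $U$, boundary data with $Z=\emptyset$, and a
minimizer which is not differentiable along a segment in $U$.
\end{prop}

\begin{proof}
Let $g$ be smooth and convex on $(0,\infty)$, with $g''=t^{-\beta}-1$ for
$t\le\frac14$ and $g=0$ for $t\ge\frac12$. Put
\[
G(p):=\tfrac12|p|^2+\sum_{j=1}^2\big(g(1-p_j)+g(1+p_j)\big).
\]
Let $p=(1-s,t)$ with $0<s<\frac14$ and $|t|<\frac14$. Then $D^2G(p)$ is
diagonal with entries $s^{-\beta}$ and $1$, and $D_2G(p)=t$.

Let $S:=\{x_1\le0,\ x_2=0\}$. For $s>0$ and $t\in\R$ set
\[
x_1=\frac2{2-\beta}s^{2-\beta}-t^2,\qquad x_2=2st,\qquad
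u=x_1+2st^2-\frac2{3-\beta}s^{3-\beta}.
\]
The map $(s,t)\mapsto x$ has Jacobian $j=4(s^{2-\beta}+t^2)>0$. For fixed
$x_2$, substituting $t=x_2/(2s)$ makes $x_1$ a strictly increasing function of
$s$. Its range is $\R$ if $x_2\ne0$, and $(0,\infty)$ if $x_2=0$. So the map is
a diffeomorphism onto $\R^2\setminus S$. Direct computation gives
\[
Du=(1-s,t),\qquad D^2_{11}u=-2s/j,\qquad D^2_{22}u=2s^{1-\beta}/j .
\]
As $x$ tends to a point of $S$ from above or below, we have $s\to0$ and
$t\to\pm|x_1|^{1/2}$ respectively. Hence $u$ extends continuously, with $u=x_1$
on $S$, and it is not differentiable on $S\setminus\{0\}$.

Let $U$ be a disk about $0$, so small that $s,|t|<\frac14$ on
$\overline U\setminus S$. Then $u$ satisfies \eqref{eq:lip} on $\overline U$.
Extend it to $\R^2$ by $\min_{y\in\overline U}[u(y)+\gamma(\cdot-y)]$, and take
$\varphi=u$. The field $V:=DG(Du)$ is divergence free in $U\setminus S$, since
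$s^{-\beta}D^2_{11}u+D^2_{22}u=0$. It is integrable on $U$, because $j$ is
bounded and $g'$ is integrable near $0$ when $\beta<2$. Let $v\in W$.
Comparison with the left endpoint of $S\cap\overline U$ gives $v\le x_1=u$ on
$S\cap U$. We integrate by parts on $U\cap\{|x_2|>\eps\}$ and let $\eps\to0$.
Since $V_2=t$, we get
\[
J[v]-J[u]\ge\int_U\ip V{D(v-u)}\,dx=2\int_{S\cap U}|x_1|^{1/2}(u-v)\,dx_1\ge0 .
\]
As $G$ is bounded, $u$ is a minimizer.

Finally, suppose $u(x)=-\bar\rho(x)$ for some $x\in U$. Then
$u(z)-u(x)=\gamma(z-x)>0$ for some $z\in\partial U$. As $Du\in N$ in
$U\setminus S$, the segment $[x,z]$ lies in $S$. But then $u(z)<u(x)$, a
contradiction. Hence $u>-\bar\rho$ in $U$, and $Z=\emptyset$.
\end{proof}

\end{document}
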